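\documentclass[a4paper,twoside,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsmath,amsfonts,latexsym}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{ethm}{Theorem}
\newtheorem{ecor}[ethm]{Corollary}
\newtheorem{elem}[ethm]{Lemma}
\newtheorem{edefi}[ethm]{Definition}
\newtheorem{erem}[ethm]{Remark}

\newenvironment{proof}{\par\noindent\emph{\textbf{Proof}}\\ $\lhd$~}{~$\rhd$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\TestV}{\mathrm{TestV}}
\newcommand{\Geo}{\mathrm{Geo}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
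\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}

\title{Regularity and second order differentiation for geodesics\\ in $\RCD(K,\infty)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the second order differentiation formula along Wasserstein geodesics in $\RCD(K,\infty)$ spaces. It was obtained by Gigli and Tamanini in finite dimension. Our formula holds for every function with a square integrable Hessian and, in finite dimension, along every test plan concentrated on geodesics, optimal or not. The proof deforms the geodesics by the heat flow and compares the dissipation of their action with a lower bound coming from Kantorovich duality.
\end{abstract}

\noindent
\textbf{R\'esum\'e} Nous \'etablissons la formule de d\'erivation d'ordre deux le long des g\'eod\'esiques de Wasserstein dans les espaces $\RCD(K,\infty)$. Elle a \'et\'e obtenue par Gigli et Tamanini en dimension finie. Notre formule vaut pour toute fonction dont la hessienne est de carr\'e int\'egrable et, en dimension finie, le long de tout plan test port\'e par des g\'eod\'esiques, optimal ou non. La preuve d\'eforme les g\'eod\'esiques par le flot de la chaleur et compare la dissipation de leur action \`a une minoration issue de la dualit\'e de Kantorovich.

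\section{Introduction}\label{sec-intro}

Geodesics of a Riemannian manifold have no acceleration. This is what relates the Hessian of a function to its convexity, through the \emph{second order differentiation formula}
\begin{equation}\label{eq-formula}
\frac{d^2}{ds^2}f(\gamma_s)=\Hess f(\dot\gamma_s,\dot\gamma_s).
\end{equation}
Both sides of \eqref{eq-formula} make sense in a metric measure space $(M,\dist,\m)$ satisfying the Riemannian curvature-dimension condition $\RCD(K,N)$. However, geodesics are defined from the distance, whereas the Hessian is defined by integration by parts, and only $\m$-almost everywhere. So \eqref{eq-formula} can only be expected for almost every geodesic with respect to a \emph{test plan}, a measure on curves whose time marginals have bounded densities.

\subsubsection*{Context of $\RCD$ spaces}

Let $(\mu_s)_{s\in[0,1]}$ be the geodesic of $(\mathcal P_2(M),W_2)$ between two measures with bounded densities and bounded supports, and let $(\varphi_s)$ be its Kantorovich potentials.

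$\bullet$ The first order formula
$$
\frac{d}{ds}\int f\,d\mu_s=\int\la\nabla f,\nabla\varphi_s\ra\,d\mu_s,\qquad f\in W^{1,2}(M),
$$
holds in every $\RCD(K,\infty)$ space, see \cite{AGS14a,GH15}.

$\bullet$ In the same generality, Gigli \cite{Gig18} built a second order calculus. He defined the space $W^{2,2}(M)$ of Sobolev functions with a Hessian in $L^2$, and its subspace $H^{2,2}(M)$, the closure of the test functions. The two may differ: on $M=[0,1]$ the function $f(x)=x$ belongs to the first and not to the second.

$\bullet$ Gigli and Tamanini \cite{GT21} proved that, if $N<\infty$ and $f\in H^{2,2}(M)$, then
\begin{equation}\label{eq-GT}
\frac{d^2}{ds^2}\int f\,d\mu_s=\int\Hess f(\nabla\varphi_s,\nabla\varphi_s)\,d\mu_s .
\end{equation}
This has become a basic tool of the finite dimensional theory. It enters, for instance, Deng's proof that $\RCD(K,N)$ spaces do not branch \cite{Den20}. It leaves three questions which, to our knowledge, have remained open.

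$\rightarrow$ The main one is whether \eqref{eq-GT} holds for $N=\infty$, the setting in which all its terms are defined. The proof in \cite{GT21} approximates $(\mu_s)$ by entropic interpolations and controls them by Li-Yau and Gaussian heat kernel estimates, which require a finite dimension.

$\rightarrow$ The second is whether \eqref{eq-GT} holds on $W^{2,2}(M)$, the whole domain of the Hessian.

$\rightarrow$ The third is whether \eqref{eq-formula} holds along families of geodesics that do not come from an optimal transport.

\subsubsection*{Context of the heat flow deformation}

$\bullet$ To differentiate the entropic cost along the heat semigroup $(T_t)_{t\ge0}$ of $\R^n$, Ripani \cite{Rip19} replaces an interpolation $(\mu_s)$ by $(T_{st}\mu_s)$ and lets the heat semigroup on vector fields act on its momentum. The Benamou-Brenier formula then gives an upper bound on the cost, whose derivative in $t$ contains the $\Gamma_2$ term. Kantorovich duality, with the potentials of the undeformed curve, gives a matching lower bound. The deformation goes back to Otto-Westdickenberg \cite{OW05} and Daneri-Savar\'e \cite{DS08}. It was used with the Hodge semigroup by Gentil \cite{Gen15}, and for incompressible flows by Baradat and Monsaingeon \cite{BM20}.

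$\bullet$ The principle that regularity can be gained by comparing almost minimizers with a dual potential is due to Brenier \cite{Bre99}, see also \cite{San18}.

\bigskip

In this paper we use the two-sided scheme of \cite{Rip19} to answer the three questions, the last one when $N<\infty$. Our main result, Theorem~\ref{thm-main}, is the following. Let $\pi$ be a test plan concentrated on geodesics, and assume that either $N<\infty$ or $\pi$ is optimal. Then, for every vector field $Z$ in the Sobolev space $W^{1,2}_C(TM)$,
$$
\frac{d}{ds}\la Z,\dot\gamma_s\ra=\nabla Z(\dot\gamma_s,\dot\gamma_s)\qquad\text{for $\pi$-a.e. }\gamma .
$$
In particular, \eqref{eq-GT} holds in every $\RCD(K,\infty)$ space and for every $f\in W^{2,2}(M)$ (Corollary~\ref{cor-W2}).

We run the heat flow for a time $t$, both in space and in the parameter $s$. Duality shows that the action decreases by at most $O(t)$. By Bochner's inequality, it decreases at a rate which controls the squared $L^2$ norm of the derivatives of the velocity. Hence, along a sequence $t\to0$, the deformed curves have accelerations bounded in $L^2$. Since they almost minimize the action, these accelerations tend weakly to zero.

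Section~\ref{sec-setting} collects the results we rely on and defines the deformation. In Section~\ref{sec-results} we compute the dissipation of the action (Theorem~\ref{thm-diss}), deduce the regularity of the deformed curves (Theorem~\ref{thm-reg}) and prove the differentiation formula (Theorem~\ref{thm-main}). We end with its form along Wasserstein geodesics (Corollary~\ref{cor-W2}) and a characterization of convexity (Corollary~\ref{cor-convex}).

\section{Setting}\label{sec-setting}

Throughout, $(M,\dist)$ is complete and separable, $\m$ has full support and is finite on bounded sets, and $(M,\dist,\m)$ is an $\RCD(K,N)$ space with $K\in\R$ and $1\le N\le\infty$, see \cite{AGS14b,AGMR15,EKS15}. In particular it is an $\RCD(K,\infty)$ space. We put $\kappa=\max(-K,0)$. When no measure is written, $\int$ is the integral over $M$ with respect to $\m$, and $\iint$ is the integral over $(0,1)\times M$ with respect to $ds\otimes\m$.

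\subsubsection*{The heat flow}

Let $T_t=e^{t\Delta}$ be the heat semigroup and $H$ the entropy relative to $\m$. The semigroup is Markov, preserves mass and acts on $\mathcal P_2(M)$. It satisfies the evolution variational inequality \cite{AGS14b,AGMR15}: for $\mu,\nu\in\mathcal P_2(M)$ and a.e. $t>0$,
$$
\frac{d}{dt}W_2^2(T_t\mu,\nu)\le\kappa W_2^2(T_t\mu,\nu)+2\,[H(\nu)-H(T_t\mu)].
$$
The volume growth of $\RCD(K,\infty)$ spaces gives $H(\mu)\ge-C(1+\int\dist^2(x_0,\cdot)\,d\mu)$. When $N<\infty$, the dimensional contraction of \cite{EKS15} gives moreover
$$
W_2^2(T_t\mu,\nu)\le e^{\kappa t}\,\big(W_2^2(\mu,\nu)+2Nt\big).
$$
We need the following consequence of these inequalities and of Gronwall's lemma. Given a bounded set $B$ and $\Lambda>0$, there is a constant $C$ such that, for all probability measures $\mu,\nu$ on $B$ and all $t\le1$,
\begin{equation}\label{eq-evi}
W_2^2(T_t\mu,\nu)\le W_2^2(\mu,\nu)+Ct,\qquad\text{provided that } N<\infty\ \text{ or }\ \nu\le\Lambda\m .
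\end{equation}

We also need Hamilton's gradient estimate, which does not involve the dimension. If $\rho\in L^2$, $0\le\rho\le\Lambda$ and $\e>0$, then $r=T_t\rho+\e$ satisfies
\begin{equation}\label{eq-hamilton}
\frac{|\nabla r|^2}{r^2}\le\frac{e^{2\kappa t}}{t}\log\Big(1+\frac{\Lambda}{\e}\Big).
\end{equation}
Indeed, let $f=\rho+\e$. The bound $|\nabla T_t\,\cdot|\le e^{\kappa t}T_t|\nabla\cdot|$ of \cite{Sav14} and the Cauchy-Schwarz inequality give
$$
r\log\frac{\Lambda+\e}{\e}\ge T_t(f\log f)-T_tf\log T_tf=\int_0^tT_\sigma\Big(\frac{|\nabla T_{t-\sigma}f|^2}{T_{t-\sigma}f}\Big)d\sigma\ge te^{-2\kappa t}\,\frac{|\nabla r|^2}{r}.
$$

\subsubsection*{Vector fields}

Unless another source is given, the facts recalled here are proved in \cite{Gig18} for all $\RCD(K,\infty)$ spaces, see also \cite{GP20}. Having fixed a measurable orthonormal frame, we view an element of the tangent module $L^2(TM)$ as a square integrable map $x\mapsto X(x)\in T_xM\subset\ell^2$. Tensors carry the Hilbert-Schmidt norm, and we identify vector fields with $1$-forms.

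The \emph{test functions} are
$$
\Test=\{f\in D(\Delta)\cap L^\infty:\ |\nabla f|\in L^\infty,\ \Delta f\in W^{1,2}\}.
$$
They form an algebra which is dense in $W^{1,2}$, contains $T_t(L^2\cap L^\infty)$ for $t>0$, and is stable under composition with smooth functions vanishing at $0$ \cite{Sav14}. The space $\TestV$ is spanned by the fields $h\nabla f$ with $h,f\in\Test$. It is dense in $L^2(TM)$.

A field $Z\in L^2(TM)$ belongs to $W^{1,2}_C(TM)$ when it has a weak covariant derivative $\nabla Z$ in $L^2$. We write $\nabla Z(X,Y)=\la\nabla_XZ,Y\ra$. By the definition of $\nabla Z$,
\begin{equation}\label{eq-ipp}
\int\nabla Z(X,Y)=-\int\la Z,\nabla_XY+Y\dv X\ra
\end{equation}
for all $X,Y\in\TestV$. We have $\TestV\subset W^{1,2}_C(TM)$ and $\Test\subset W^{2,2}(M)$. If $X\in\TestV$, then $|X|^2\in W^{1,2}$ and $|\nabla|X|^2|\le2|X||\nabla X|$. If $f\in W^{2,2}(M)$, then $\nabla f\in W^{1,2}_C(TM)$, and $\nabla\nabla f=\Hess f$ is symmetric.

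The \emph{Hodge energy} is $\mathcal E(X,Y)=\int(\la\mathrm dX,\mathrm dY\ra+\dv X\dv Y)$, and $H^{1,2}_H$ is the closure of $\TestV$ for the norm $(\|X\|_2^2+\mathcal E(X,X))^{1/2}$. One has $H^{1,2}_H\subset W^{1,2}_C(TM)$, together with the integrated Bochner inequality
\begin{equation}\label{eq-bochner}
\int|\nabla X|^2\le\mathcal E(X,X)+\kappa\int|X|^2,\qquad X\in H^{1,2}_H .
\end{equation}
For $h\in\R+\Test$ and $X\in\TestV$ we have $hX\in\TestV$ and
\begin{equation}\label{eq-leibniz}
\begin{gathered}
\mathrm d(hX)=h\,\mathrm dX+\nabla h\wedge X,\qquad\dv(hX)=h\dv X+\la\nabla h,X\ra,\\
\nabla(hX)=h\nabla X+\nabla h\otimes X .
\end{gathered}
\end{equation}
Since $h$ and $\nabla h$ are bounded, multiplication by $h$ preserves $H^{1,2}_H$, and \eqref{eq-leibniz} extends to this space.

Let $\Delta_H\ge0$ be the self-adjoint operator associated with $(\mathcal E,H^{1,2}_H)$, and let $\mathbf T_t=e^{-t\Delta_H}$. For $f\in W^{1,2}$ and $X\in L^2(TM)$,
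\begin{equation}\label{eq-hodge}
\mathbf T_t\nabla f=\nabla T_tf,\qquad|\mathbf T_tX|\le e^{\kappa t}\,T_t|X| .
\end{equation}
The second property is the Hess-Schrader-Uhlenbrock inequality, proved in $\RCD(K,\infty)$ spaces by Braun \cite{Bra22}.

We denote by $\V$ the space of bounded fields in $H^{1,2}_H$.

\begin{elem}\label{lem-ipp}
Formula \eqref{eq-ipp} holds for all $Z\in W^{1,2}_C(TM)$ and $X,Y\in\V$. In particular,
\begin{equation}\label{eq-square}
\int\nabla Y(X,Y)=-\frac12\int|Y|^2\dv X,\qquad X,Y\in\V .
\end{equation}
\end{elem}

\begin{proof}
Say that $X_k\to X$ \emph{boundedly} if the $X_k$ are uniformly bounded and $(X_k,\nabla X_k,\dv X_k)$ tends to $(X,\nabla X,\dv X)$ in $L^2$. Both sides of \eqref{eq-ipp} are continuous for this convergence of $X$ and $Y$. If $X\in\TestV$ and $h-1\in W^{1,2}\cap L^\infty$, the test fields $(T_th)X$ converge boundedly to $hX$ as $t\to0$. So \eqref{eq-ipp} holds for fields of the form $hX$.

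Now let $X\in\V$ and take $X_k\in\TestV$ converging to $X$ in $H^{1,2}_H$. By \eqref{eq-bochner}, $\nabla X_k\to\nabla X$ in $L^2$. Put $h_k=\Theta(|X_k|^2)$, where $\Theta\in C_c^\infty(\R)$ equals $1$ on $[0,\|X\|_\infty^2+1]$. The fields $h_kX_k$ are uniformly bounded, and $h_k=1$ outside the set $E_k=\{|X_k|^2>\|X\|^2_\infty+1\}$, whose measure tends to $0$. Moreover $|\nabla h_k||X_k|\le C\,\mathbf 1_{E_k}|\nabla X_k|$, which tends to $0$ in $L^2$. Hence $h_kX_k\to X$ boundedly. The same applies to $Y$, and \eqref{eq-ipp} follows. The choice $Z=Y$ gives \eqref{eq-square}.
\end{proof}

\subsubsection*{Test plans}

A \emph{test plan} is a probability measure $\pi$ on $C([0,1],M)$, with finite kinetic energy, such that the law $\mu_s$ of $\gamma_s$ satisfies $\mu_s\le\Lambda\m$ for some $\Lambda$ and all $s$. By \cite[Section 2.3]{Gig18}, there is a unique velocity $\dot\gamma_s\in T_{\gamma_s}M$, defined $ds\otimes\pi$-a.e., with the following property. For each $f\in W^{1,2}$ and $\pi$-a.e. $\gamma$, the function $f\circ\gamma$ is Sobolev on $(0,1)$ and
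\begin{equation}\label{eq-velocity}
(f\circ\gamma)'(s)=\la\nabla f,\dot\gamma_s\ra .
\end{equation}
Here and below, fields paired with $\dot\gamma_s$ are evaluated at $\gamma_s$. The norm $|\dot\gamma_s|$ is the metric speed of $\gamma$.

Geodesics are always minimizing and have constant speed. We write $\Geo(B)$ for the set of geodesics contained in $B$.

\begin{edefi}[Bounded geodesic plan]
A bounded geodesic plan is a test plan $\pi$ concentrated on $\Geo(B)$, for some closed bounded set $B$. We denote by $L$ the diameter of $B$ and by
$$
\A=\frac12\int\dist^2(\gamma_0,\gamma_1)\,d\pi
$$
the action of $\pi$.
\end{edefi}

A plan concentrated on geodesics is \emph{optimal} if $(\gamma_0,\gamma_1)$ is an optimal coupling for $W_2$. Normalized restrictions of optimal plans are optimal. Two absolutely continuous measures of $\mathcal P_2(M)$ are joined by a unique optimal plan \cite{RS14}, and $H$ is $K$-convex along its marginals. If the two measures have bounded densities and supports, this plan is a bounded geodesic plan, with a constant $\Lambda$ depending only on these bounds and on $K$ \cite{AGS14b,AGMR15}.

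\subsubsection*{Dual formulation}

A \emph{subsolution} is a function $\varphi_s(x)$ on $(0,1)\times M$ which vanishes for $x$ outside a bounded set, is Lipschitz on $I\times M$ for every compact $I\subset(0,1)$, and satisfies
\begin{equation}\label{eq-HJ}
\partial_s\varphi+\frac12|\nabla\varphi|^2\le0\qquad\text{a.e.}
\end{equation}
Let $\varphi_0$ be Lipschitz with bounded support. By \cite[Section 3]{AGS14a}, the Hopf-Lax formula $\varphi_s(y)=\inf_x\{\varphi_0(x)+\dist^2(x,y)/2s\}$ defines a subsolution, which is Lipschitz on $[0,1]\times M$. It satisfies
\begin{equation}\label{eq-HL}
\varphi_{s'}(y)-\varphi_s(x)\le\frac{\dist^2(x,y)}{2(s'-s)},\qquad0\le s<s'\le1 .
\end{equation}
If $\pi$ is an optimal bounded geodesic plan, one can choose $\varphi_0$ so that
\begin{equation}\label{eq-dual}
\int\varphi_1\,d\mu_1-\int\varphi_0\,d\mu_0=\A .
\end{equation}
Indeed, Kantorovich duality gives a bounded function $\psi$ on $\supp\mu_1$ such that $\int\psi\,d\mu_1-\int\phi\,d\mu_0=\A$, where $\phi(x)=\sup_{y\in\supp\mu_1}\{\psi(y)-\dist^2(x,y)/2\}$. After adding a constant we have $\phi\ge0$ on $\supp\mu_0$, and we take $\varphi_0=\max(\phi,0)$. When \eqref{eq-dual} holds, we call $(\varphi_s)$ \emph{Kantorovich potentials} of $\pi$. By the metric Brenier theorem \cite{AGS14a} and the first order formula \cite{GH15},
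\begin{equation}\label{eq-brenier}
\dot\gamma_s=\nabla\varphi_s(\gamma_s)\quad ds\otimes\pi\text{-a.e.},\qquad\int|\nabla\varphi_s|^2d\mu_s=2\A\quad\text{for all }s\in[0,1].
\end{equation}

\subsubsection*{The deformed curves}

Let $\pi$ be a bounded geodesic plan and let $\Gamma\subset\Geo(B)$ be a Borel set. The density and the momentum carried by $\Gamma$ are defined by
$$
\int f\rho^\Gamma_s=\int_\Gamma f(\gamma_s)\,d\pi,\qquad\int\la X,j^\Gamma_s\ra=\int_\Gamma\la X,\dot\gamma_s\ra\,d\pi .
$$
We have $\rho^\Gamma_s\le\Lambda$ and $|j^\Gamma_s|\le L\rho^\Gamma_s$, and Jensen's inequality gives, for a.e. $s$,
\begin{equation}\label{eq-jensen}
\int\frac{|j_s^\Gamma|^2}{\rho_s^\Gamma}\le\int_\Gamma\dist^2(\gamma_0,\gamma_1)\,d\pi .
\end{equation}
We extend $\rho^\Gamma_s$ by $\rho_0^\Gamma$ for $s<0$ and by $\rho_1^\Gamma$ for $s>1$, and we extend $j^\Gamma_s$ by zero. By \eqref{eq-velocity}, the equation $\partial_s\rho^\Gamma+\dv j^\Gamma=0$ holds weakly on $\R\times M$.

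\begin{edefi}[Deformed curve]
Let $p_t(s)=(4\pi t)^{-1/2}e^{-s^2/4t}$. For $0<t\le1$ we set
$$
\rho^{\Gamma,t}_s=\int_\R p_t(s-\sigma)\,T_t\rho^\Gamma_\sigma\,d\sigma,\qquad j^{\Gamma,t}_s=\int_\R p_t(s-\sigma)\,\mathbf T_tj^\Gamma_\sigma\,d\sigma .
$$
Given $\e>0$, the deformed curve associated with $(\Gamma,t,\e)$ is
$$
r=\rho^{\Gamma,t}+\e,\qquad j=j^{\Gamma,t},\qquad v=j/r .
$$
Its kinetic energy and its dissipation are
$$
e(t,s)=\frac12\int r|v|^2,\qquad D(t,s)=\int r\,\big(|\nabla v|^2+|\partial_sv|^2\big).
$$
\end{edefi}

The pair $(\rho^{\Gamma,t},j^{\Gamma,t})$ is additive in $\Gamma$, and converges to $(\rho^\Gamma,j^\Gamma)$ in $L^2((0,1)\times M)$ as $t\to0$. It is a smooth function of $(t,s)$ with values in $D(\Delta)\times D(\Delta_H)$. For fixed $t$ it is also smooth in $s$ with values in $L^\infty$. From \eqref{eq-hodge} and the symmetry of the semigroups we get
\begin{equation}\label{eq-system}
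\partial_tr=\Delta r+\partial_s^2r,\qquad\partial_tj=-\Delta_Hj+\partial^2_sj,\qquad\partial_sr+\dv j=0,
\end{equation}
and $|j|\le e^\kappa L\rho^{\Gamma,t}$. Therefore
\begin{equation}\label{eq-bounded}
|v|\le e^\kappa L,\qquad e(t,s)\le e^{2\kappa}L^2\,\pi(\Gamma).
\end{equation}
Finally, $\rho^{\Gamma,t}_s$ is a test function, so $\log r$ and all powers of $r$ belong to $\R+\Test$. Thus $j$ and $v$ belong to $\V$. So does $\nabla r$, by the first identity in \eqref{eq-hodge}.

\section{Main results}\label{sec-results}

We begin with the evolution of the kinetic energy under the deformation. At this stage we do not use that the curves charged by $\pi$ are minimizing.

\begin{ethm}[Dissipation of the action]\label{thm-diss}
Every deformed curve satisfies
\begin{equation}\label{eq-diss}
\partial_te-\partial_s^2e+D\le2\kappa e .
\end{equation}
\end{ethm}

\begin{proof}
If $(r',j')$ is the value of $(r,j)$ at another point $(t',s')$, then
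$$
\frac{|j'|^2}{2r'}-\frac{|j|^2}{2r}-\la v,j'-j\ra+\frac{|v|^2}{2}(r'-r)=\frac{|j'-j-(r'-r)v|^2}{2r'} .
$$
Since $r'\ge\e$ and $v$ is bounded, $e$ is $C^1$, and $\partial e=\int(\la v,\partial j\ra-\frac12|v|^2\partial r)$ for $\partial=\partial_t$ or $\partial_s$. We differentiate once more in $s$ and use $r\partial_sv=\partial_sj-v\partial_sr$, to get
$$
\partial_s^2e=\int\Big(\la v,\partial_s^2j\ra-\frac12|v|^2\partial^2_sr+r|\partial_sv|^2\Big).
$$
By \eqref{eq-system}, and by \eqref{eq-square} with $X=\nabla r$ and $Y=v$,
\begin{equation}\label{eq-de}
\partial_te-\partial_s^2e=-\mathcal E(j,v)+\int\nabla v(\nabla r,v)-\int r|\partial_sv|^2 .
\end{equation}
To bound $\mathcal E(j,v)$ we use the classical conjugation by a weight. Let $\theta=\frac12\log r$ and $U=\sqrt r\,v\in\V$, so that $j=e^\theta U$ and $v=e^{-\theta}U$. By \eqref{eq-leibniz} and the identity $|\nabla\theta\wedge U|^2+\la\nabla\theta,U\ra^2=|\nabla\theta|^2|U|^2$,
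$$
\mathcal E(j,v)=\mathcal E(U,U)-\int|\nabla\theta|^2|U|^2,\qquad\int\la\nabla j,\nabla v\ra=\int|\nabla U|^2-\int|\nabla\theta|^2|U|^2 .
$$
We apply \eqref{eq-bochner} to $U$. Since $\int|U|^2=2e$ and $\nabla j=r\nabla v+\nabla r\otimes v$, this gives
$$
\mathcal E(j,v)\ge\int\la\nabla j,\nabla v\ra-2\kappa e=\int r|\nabla v|^2+\int\nabla v(\nabla r,v)-2\kappa e .
$$
Together with \eqref{eq-de}, this is \eqref{eq-diss}.
\end{proof}

\begin{erem}
For a smooth Wasserstein geodesic in $\R^n$ and $t=\e=0$, the term $\int r|\nabla v|^2$ is $\int|\Hess\varphi_s|^2d\mu_s$, the second derivative of the entropy. It corresponds to the $\Gamma_2$ term in the computation of \cite{Rip19}.
\end{erem}

The next theorem matches \eqref{eq-diss} with a lower bound given by duality. Given a deformed curve and a subsolution $\varphi$, we define the \emph{duality gap}
\begin{equation}\label{eq-gap}
g=\frac12|v|^2-\la v,\nabla\varphi\ra-\partial_s\varphi\ \ge\ \frac12|v-\nabla\varphi|^2 ,
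\end{equation}
where the inequality is \eqref{eq-HJ}. A plan which is not optimal has no Kantorovich potentials. In that case we cut it into thin bundles of geodesics and give each bundle its own subsolution.

\begin{ethm}[Regularity of the deformed curves]\label{thm-reg}
Let $\pi$ be a bounded geodesic plan, and assume that either $N<\infty$ or $\pi$ is optimal. Let $\zeta\in C^\infty_c(0,1)$ with $0\le\zeta\le1$, and let $\mathcal Q$ be a finite Borel partition of $\Geo(B)$. Then there is a constant $C$ such that, for every $\tau\in(0,1/2)$, one can find
\begin{itemize}
\item a Borel partition $\Gamma_1,\dots,\Gamma_n$ which refines $\mathcal Q$, with $\log n\le C\log(1/\tau)$,
\item subsolutions $\varphi^1,\dots,\varphi^n$ which are $C$-Lipschitz on $\supp\zeta\times M$,
\item a time $t\in[\tau/2,\tau]$,
\end{itemize}
for which the deformed curves $(r_i,j_i,v_i)$ associated with $(\Gamma_i,t,\tau/n)$ satisfy
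\begin{equation}\label{eq-reg}
\sum_i\int_0^1\zeta e_i\,ds\le\A\int_0^1\zeta\,ds+C\tau,\qquad\sum_i\int_0^1\zeta D_i\,ds\le C,\qquad\sum_i\iint\zeta r_ig_i\le C\tau .
\end{equation}
\end{ethm}

\begin{proof}
The constant $C$ may change from line to line, but never depends on $\tau$ or $t$.

\emph{Choice of the subsolutions.} We construct the $\Gamma_i$ and the $\varphi^i$, all vanishing outside a fixed bounded set, with the following property. There is $c\in\R$ such that, for all $\sigma\in[0,1]$, $s\in(0,1)$ and $t\le\tau$,
\begin{equation}\label{eq-twosided}
c+\A-\frac{\A(1-\sigma)^2+C\tau}{1-s}\ \le\ \sum_i\int\varphi^i_s\,T_t\rho^{\Gamma_i}_\sigma\ \le\ c+\frac{\A\sigma^2+C\tau}{s}.
\end{equation}

If $\pi$ is optimal, we keep the partition $\mathcal Q$ and take all the $\varphi^i$ equal to Kantorovich potentials $\varphi$ of $\pi$. The sum in \eqref{eq-twosided} is then $\int\varphi_s\,dT_t\mu_\sigma$, and \eqref{eq-HL} gives
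$$
\int\varphi_1\,d\mu_1-\frac{W_2^2(T_t\mu_\sigma,\mu_1)}{2(1-s)}\le\int\varphi_s\,dT_t\mu_\sigma\le\int\varphi_0\,d\mu_0+\frac{W_2^2(T_t\mu_\sigma,\mu_0)}{2s}.
$$
Since $\mu_0,\mu_1\le\Lambda\m$, we can apply \eqref{eq-evi}. With \eqref{eq-dual}, this yields \eqref{eq-twosided} for $c=\int\varphi_0\,d\mu_0$.

If $N<\infty$, the Bishop-Gromov inequality allows us to split $B$ into at most $C\tau^{-N}$ Borel cells of diameter at most $\tau$. We refine $\mathcal Q$ according to the cells which contain $\gamma_0$ and $\gamma_1$, and obtain $n\le C\tau^{-2N}$ nonempty sets $\Gamma_i$. Let $x_i,y_i$ be the endpoints of one geodesic of $\Gamma_i$, and consider the subsolution
$$
\varphi^i_s(x)=\min\Big\{0,\ \frac{\dist^2(x,x_i)}{2s}-L^2\Big\}.
$$
By the triangle inequality and the bound $\dist(x_i,y_i)\le L$,
\begin{equation}\label{eq-cones}
\frac{\dist^2(x_i,y_i)}{2}-\frac{\dist^2(x,y_i)}{2(1-s)}\ \le\ \varphi^i_s(x)+L^2\ \le\ \frac{\dist^2(x,x_i)}{2s}.
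\end{equation}
We apply \eqref{eq-evi} to the normalization of $\rho^{\Gamma_i}_\sigma\m$ and to $\nu=\delta_{x_i}$. Since $\dist(\gamma_\sigma,x_i)\le\sigma\dist(\gamma_0,\gamma_1)+\tau$ on $\Gamma_i$, we get
$$
\int\dist^2(\cdot,x_i)\,T_t\rho^{\Gamma_i}_\sigma\le\int_{\Gamma_i}\big(\sigma^2\dist^2(\gamma_0,\gamma_1)+C\tau\big)\,d\pi .
$$
The same holds with $y_i$ and $1-\sigma$ in place of $x_i$ and $\sigma$. Moreover $\dist^2(x_i,y_i)\ge\dist^2(\gamma_0,\gamma_1)-C\tau$ on $\Gamma_i$. We integrate \eqref{eq-cones} against $T_t\rho_\sigma^{\Gamma_i}$ and sum over $i$. This gives \eqref{eq-twosided} for $c=-L^2$.

\emph{Lower bound on the action.} From now on $\e=\tau/n$. For $0<t\le\tau$ let
$$
E(t)=\sum_i\int_0^1\zeta(s)\,e_i(t,s)\,ds,\qquad\Phi(t,s)=\sum_i\int\varphi^i_s\,\rho^{\Gamma_i,t}_s .
$$
Inequality \eqref{eq-twosided} holds for all $\sigma\in\R$, because projecting $\sigma$ on $[0,1]$ increases neither $\sigma^2$ nor $(1-\sigma)^2$. We integrate it against $p_t(s-\sigma)\,d\sigma$, which has mean $s$ and variance $2t$, and obtain
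\begin{equation}\label{eq-Phi}
|\Phi(t,s)-c-s\A|\le C\tau,\qquad s\in\supp\zeta .
\end{equation}
By the continuity equation in \eqref{eq-system}, for a.e. $s$,
$$
\partial_s\Phi=\sum_i\int\big((r_i-\e)\,\partial_s\varphi^i+\la j_i,\nabla\varphi^i\ra\big)=\sum_i\Big(e_i-\int r_ig_i-\e\int\partial_s\varphi^i\Big).
$$
On $\supp\zeta$ the last terms contribute at most $Cn\e=C\tau$ in absolute value. We multiply by $\zeta$, integrate by parts and use \eqref{eq-Phi}. This gives
\begin{equation}\label{eq-lower}
E(t)\ge\A\int_0^1\zeta\,ds+\sum_i\iint\zeta r_ig_i-C\tau .
\end{equation}

\emph{Upper bound on the action.} As $t\to0$ with $\tau$ fixed, $E(t)$ converges to $\sum_i\iint\zeta\,\frac{|j^{\Gamma_i}|^2}{2(\rho^{\Gamma_i}+\e)}$. By \eqref{eq-jensen}, this limit is at most $\A\int_0^1\zeta\,ds$. We multiply \eqref{eq-diss} by $\zeta$, sum over $i$ and integrate, moving $\partial_s^2$ onto $\zeta$. Since $\sum_ie_i$ is bounded by \eqref{eq-bounded}, we get
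\begin{equation}\label{eq-upper}
E(t)+\sum_i\int_0^t\!\!\int_0^1\zeta(s)\,D_i(t',s)\,ds\,dt'\le\A\int_0^1\zeta\,ds+C\tau .
\end{equation}

Comparing \eqref{eq-lower} and \eqref{eq-upper}, we see that the first and third estimates of \eqref{eq-reg} hold for all $t\le\tau$. For $t=\tau$ the comparison also gives $\sum_i\int_0^\tau\!\int_0^1\zeta D_i\,ds\,dt'\le C\tau$. Hence the second estimate holds for some $t\in[\tau/2,\tau]$.
\end{proof}

We can now prove the differentiation formula.

\begin{ethm}[Second order differentiation formula]\label{thm-main}
Let $(M,\dist,\m)$ be an $\RCD(K,N)$ space with $1\le N\le\infty$, and let $\pi$ be a test plan concentrated on geodesics. Assume that either $N<\infty$ or $\pi$ is optimal.
\begin{itemize}
\item[(a)] If $Z\in W^{1,2}_C(TM)$, then for $\pi$-a.e. $\gamma$ the function $s\mapsto\la Z,\dot\gamma_s\ra$ belongs to $W^{1,2}(0,1)$, and
$$
\frac{d}{ds}\la Z,\dot\gamma_s\ra=\nabla Z(\dot\gamma_s,\dot\gamma_s)\qquad\text{for a.e. }s .
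$$
\item[(b)] If $f\in W^{2,2}(M)$, then for $\pi$-a.e. $\gamma$ the function $f\circ\gamma$ belongs to $W^{2,2}(0,1)$, and \eqref{eq-formula} holds for a.e. $s$.
\end{itemize}
\end{ethm}

\begin{proof}
By \eqref{eq-velocity}, $(b)$ is the case $Z=\nabla f$ of $(a)$. To prove $(a)$, it is enough to show that
\begin{equation}\label{eq-goal}
R(Z):=\int\!\!\int_0^1\big(\chi'(s)\la Z,\dot\gamma_s\ra+\chi(s)\nabla Z(\dot\gamma_s,\dot\gamma_s)\big)\,ds\,d\pi=0
\end{equation}
for every $\chi\in C_c^\infty(0,1)$ and every bounded geodesic plan satisfying the assumption. Indeed, we can then apply \eqref{eq-goal} to the normalized restriction of $\pi$ to any Borel subset of any $\Geo(B)$. So the inner integral vanishes for $\pi$-a.e. $\gamma$, simultaneously for a countable family of $\chi$ which is dense for the $C^1$ norm. This proves $(a)$, since $|Z|\circ\gamma$ and $|\nabla Z|\circ\gamma$ belong to $L^2(0,1)$ for $\pi$-a.e. $\gamma$.

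Let then $\pi$ be a bounded geodesic plan. We fix $\chi$, with $|\chi|\le1$, and $\zeta$ as in Theorem~\ref{thm-reg}, with $\zeta=1$ on $\supp\chi$.

\emph{Choice of the partition.} Let $\eta>0$. The map $\gamma\mapsto\dot\gamma$ takes its values in the Hilbert space $L^2((0,1),\ell^2)$. It is the limit in $L^2(\pi)$ of its conditional expectations with respect to finite partitions. Let $\mathcal Q$ be such a partition, let $y^Q$ be the mean of $\dot\gamma$ on $Q\in\mathcal Q$, and let $V^Q_s(x)$ be the orthogonal projection of $\mathbf 1_B(x)\,y^Q_s$ on $T_xM$. Then $|V^Q|\le L\mathbf 1_B$, and we can choose $\mathcal Q$ so that
\begin{equation}\label{eq-eta}
\sum_{Q\in\mathcal Q}\int_Q\int_0^1|\dot\gamma_s-V^Q_s|^2\,ds\,d\pi\le\eta^2 .
\end{equation}
For each $\tau$ we take the objects given by Theorem~\ref{thm-reg}, and we set
$$
R_\tau(Z)=\sum_i\iint\big(\chi'\la Z,j_i\ra+\chi\nabla Z(j_i,v_i)\big).
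$$
By additivity, $\sum_ir_i\le\Lambda+\tau\le\Lambda+1$. We will show that $R_\tau(Z)\to0$ as $\tau\to0$, and then compare $R_\tau(Z)$ with $R(Z)$.

\emph{The acceleration is bounded.} We have $\partial_sj_i=r_i\partial_sv_i-v_i\dv j_i$. Lemma~\ref{lem-ipp}, with $X=j_i$ and $Y=v_i$, gives
$$
\frac{d}{ds}\int\la Z,j_i\ra=\int\nabla Z(j_i,v_i)+\int r_i\la Z,a_i\ra,\qquad a_i:=\partial_sv_i+\nabla_{v_i}v_i .
$$
Hence $R_\tau(Z)=-\sum_i\iint\chi r_i\la Z,a_i\ra$. By \eqref{eq-bounded}, $\int r_i|a_i|^2\le CD_i$. So \eqref{eq-reg} and the Cauchy-Schwarz inequality yield
\begin{equation}\label{eq-L2}
|R_\tau(Z)|\le C\,\|Z\|_{L^2(TM)}\qquad\text{for all }Z\in W^{1,2}_C(TM),
\end{equation}
with $C$ independent of $\tau$ and $Z$.

\emph{The acceleration tends to zero.} Let $X\in\TestV$. By Lemma~\ref{lem-var} below,
\begin{equation}\label{eq-three}
R_\tau(X)=\sum_i\iint\Big(r_i\la v_i-\nabla\varphi^i,w_i\ra-\chi\,r_ig_i\dv X-\chi\,g_i\la\nabla r_i,X\ra\Big),
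\end{equation}
where $w_i=\chi'X+\chi(\nabla_{v_i}X-\nabla_Xv_i)$. We bound the three terms, with constants depending on $X$.

Since $X$ and $v_i$ are bounded, the second estimate in \eqref{eq-reg} gives $\sum_i\iint r_i|w_i|^2\le C$. By \eqref{eq-gap} and the third estimate in \eqref{eq-reg}, the first term of \eqref{eq-three} is at most $C\sqrt\tau$ in absolute value. The same holds for the second term, because $\dv X\in L^2$ and $g_i\le C\sqrt{g_i}$ on $\supp\zeta$. For the third term we use \eqref{eq-hamilton}. Since $t\ge\tau/2$, $\e=\tau/n$ and $\log n\le C\log(1/\tau)$, it gives
$$
|\nabla r_i|\le C\,r_i\,\sqrt{\tau^{-1}\log(1/\tau)} .
$$
Using the third estimate in \eqref{eq-reg} once more, we conclude that $|R_\tau(X)|\le C\sqrt{\tau\log(1/\tau)}$. As $\TestV$ is dense in $L^2(TM)$, the uniform bound \eqref{eq-L2} now implies that
\begin{equation}\label{eq-zero}
\lim_{\tau\to0}R_\tau(Z)=0\qquad\text{for all }Z\in W^{1,2}_C(TM).
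\end{equation}

\emph{Passage to the limit.} We write $V_i=V^Q$ when $\Gamma_i\subset Q$. By additivity,
$$
\sum_i\iint\zeta r_i|v_i-V_i|^2\le2\sum_i\int_0^1\zeta e_i\,ds+\sum_{Q\in\mathcal Q}\iint\zeta\Big((\rho^{Q,t}+\tau)|V^Q|^2-2\la j^{Q,t},V^Q\ra\Big).
$$
The partition $\mathcal Q$ does not depend on $\tau$, so $(\rho^{Q,t},j^{Q,t})\to(\rho^Q,j^Q)$ in $L^2$ as $\tau\to0$. Moreover $2\A=\int|\dot\gamma_s|^2d\pi$ for a.e. $s$. The first estimate in \eqref{eq-reg} therefore gives
\begin{equation}\label{eq-strong}
\limsup_{\tau\to0}\sum_i\iint\zeta r_i|v_i-V_i|^2\le\sum_{Q\in\mathcal Q}\int_Q\int_0^1\zeta\,|\dot\gamma_s-V_s^Q|^2\,ds\,d\pi\le\eta^2 .
\end{equation}
Let $R'_\tau(Z)$ be defined as $R_\tau(Z)$, with $\nabla Z(j_i,V_i)$ in place of $\nabla Z(j_i,v_i)$. By additivity again, as $\tau\to0$,
\begin{align*}
R'_\tau(Z)&=\sum_{Q\in\mathcal Q}\iint\big(\chi'\la Z,j^{Q,t}\ra+\chi\nabla Z(j^{Q,t},V^Q)\big)\\
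&\longrightarrow\ R'(Z):=\sum_{Q\in\mathcal Q}\int_Q\int_0^1\big(\chi'\la Z,\dot\gamma_s\ra+\chi\nabla Z(\dot\gamma_s,V_s^Q)\big)\,ds\,d\pi .
\end{align*}
Put $C_0=e^\kappa L\sqrt{\Lambda+1}\,\|\nabla Z\|_2$, which does not depend on $\eta$. By the Cauchy-Schwarz inequality, \eqref{eq-strong} gives $\limsup_{\tau\to0}|R_\tau(Z)-R'_\tau(Z)|\le C_0\eta$, and \eqref{eq-eta} gives $|R(Z)-R'(Z)|\le C_0\eta$. With \eqref{eq-zero} we obtain $|R(Z)|\le2C_0\eta$. Since $\eta$ is arbitrary, \eqref{eq-goal} follows.
\end{proof}

It remains to prove the identity used in \eqref{eq-three}. It expresses the first variation of the action in terms of the duality gap.

\begin{elem}\label{lem-var}
Let $(r,j,v)$ be a deformed curve, $\varphi$ a subsolution and $g$ the gap \eqref{eq-gap}. Let $Y_s=\chi(s)X$, with $\chi\in C^\infty_c(0,1)$ and $X\in\TestV$, and put $w=\partial_sY+\nabla_vY-\nabla_Yv$. Then
$$
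\iint\big(\la\partial_sY,j\ra+\nabla Y(j,v)\big)=\iint\big(r\la v-\nabla\varphi,w\ra-g\dv(rY)\big).
$$
\end{elem}

\begin{proof}
Let $\alpha=-\dv(rY)$. It is a smooth, compactly supported function of $s$ with values in $L^2$. By \eqref{eq-square}, $\frac12\int|v|^2\alpha=\int r\la\nabla_Yv,v\ra$. Therefore
\begin{equation}\label{eq-var1}
\iint\big(\la\partial_sY,j\ra+\nabla Y(j,v)\big)=\iint\Big(r\la v,w\ra+\frac12|v|^2\alpha\Big).
\end{equation}
Consider now the square integrable field
$$
\beta=\nabla_jY+Y\dv j-\nabla_Yj-j\dv Y .
$$
For $f\in\Test$, Lemma~\ref{lem-ipp} gives $\int\la\nabla f,\beta\ra=\int(\Hess f(Y,j)-\Hess f(j,Y))=0$. By density, $\int\la\nabla\varphi_s,\beta\ra=0$. On the other hand, \eqref{eq-leibniz} and the continuity equation give
$$
\partial_s(rY)+\beta=rw+\alpha v .
$$
It follows that
\begin{equation}\label{eq-var2}
\iint\la\nabla\varphi,rw+\alpha v\ra=\iint\la\nabla\varphi,\partial_s(rY)\ra=\iint\varphi\,\partial_s\alpha=-\iint\alpha\,\partial_s\varphi .
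\end{equation}
By \eqref{eq-var2}, the right hand side of \eqref{eq-var1} equals $\iint(r\la v-\nabla\varphi,w\ra+g\alpha)$, as claimed.
\end{proof}

\begin{erem}
Let $\pi$ be the optimal plan between any two absolutely continuous measures of $\mathcal P_2(M)$. It is a countable convex combination of optimal bounded geodesic plans: it suffices to restrict it to sets on which the endpoints, and the values of the two densities at the endpoints, are bounded. Hence, for $f\in W^{2,2}(M)$ and $\pi$-a.e. $\gamma$, we have $f\circ\gamma\in W^{2,2}(0,1)$ and
$$
|(f\circ\gamma)''(s)|\le|\Hess f|(\gamma_s)\,\dist^2(\gamma_0,\gamma_1)\qquad\text{for a.e. }s.
$$
\end{erem}

Along a Wasserstein geodesic, the integrated formula holds at every time, including the endpoints. For $N<\infty$, and for $f$ and $Z$ in the closures of $\Test$ and $\TestV$, the next statement is the theorem of \cite{GT21}.

\begin{ecor}[Wasserstein geodesics]\label{cor-W2}
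Let $(M,\dist,\m)$ be an $\RCD(K,\infty)$ space. Let $(\mu_s)_{s\in[0,1]}$ be the $W_2$-geodesic between two measures with bounded densities and supports, and let $(\varphi_s)$ be Kantorovich potentials. For every $Z\in W^{1,2}_C(TM)$ the function $s\mapsto\int\la Z,\nabla\varphi_s\ra\,d\mu_s$ is $C^1$ on $[0,1]$, and
$$
\frac{d}{ds}\int\la Z,\nabla\varphi_s\ra\,d\mu_s=\int\nabla Z(\nabla\varphi_s,\nabla\varphi_s)\,d\mu_s .
$$
For every $f\in W^{2,2}(M)$ the function $s\mapsto\int f\,d\mu_s$ is $C^2$ on $[0,1]$ and satisfies \eqref{eq-GT}.
\end{ecor}

\begin{proof}
By Theorem~\ref{thm-main} and \eqref{eq-brenier}, both formulas hold in the sense of distributions on $(0,1)$. Write $\mu_s=\rho_s\m$. Since $\rho_s$ and $\nabla\varphi_s$ are uniformly bounded, it suffices to show that $\rho_s$ and $\sqrt{\rho_s}\,\nabla\varphi_s$ are continuous in $L^2$ on $[0,1]$.

The curve $\rho_s$ is weakly continuous in $L^2$. The function $s\mapsto H(\mu_s)$ is finite, semiconvex and lower semicontinuous on $[0,1]$, hence continuous. As $z\mapsto z\log z-z^2/2\Lambda$ is convex on $[0,\Lambda]$, the function $H(\mu_s)-\|\rho_s\|_2^2/2\Lambda$ is lower semicontinuous. So $\|\rho_s\|_2$ is upper semicontinuous, and $\rho_s$ is strongly continuous.

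The curve $\varphi_s$ is continuous in $L^2$ and bounded in $W^{1,2}$, so $\nabla\varphi_s$ is weakly continuous. Hence $\sqrt{\rho_s}\,\nabla\varphi_s$ is weakly continuous. Its norm is constant by \eqref{eq-brenier}, so it is strongly continuous.
\end{proof}

Finally, we characterize lower bounds on the Hessian. Equivalences of this type were obtained by Ketterer \cite{Ket15} and Han \cite{Han18} under additional regularity assumptions on $f$.

\begin{ecor}[Convexity]\label{cor-convex}
Let $(M,\dist,\m)$ be an $\RCD(K,\infty)$ space, $f\in W^{2,2}(M)$ and $\lambda\in\R$. The following statements are equivalent:
\begin{itemize}
\item[(i)] $\Hess f(X,X)\ge\lambda|X|^2$ a.e., for every $X\in L^2(TM)$;
\item[(ii)] for every geodesic as in Corollary~\ref{cor-W2}, the function $s\mapsto\int f\,d\mu_s-\frac\lambda2s^2\,W_2^2(\mu_0,\mu_1)$ is convex.
\end{itemize}
\end{ecor}

\begin{proof}
$(i)\Rightarrow(ii)$ This follows from \eqref{eq-GT} and \eqref{eq-brenier}.

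$(ii)\Rightarrow(i)$ Consider the bounded quadratic form
$$
S(X)=\frac{\Hess f(X,X)-\lambda|X|^2}{1+|\Hess f|}.
$$
We apply $(ii)$ to all the restrictions of an optimal bounded geodesic plan. By Theorem~\ref{thm-main}, $S(\dot\gamma_s)\ge0$ a.e. for every such plan.

Let $h\in\Test$ with $\Delta h\in L^\infty$, and let $\nu$ be the normalized restriction of $\m$ to a bounded Borel set. Let $\nu_\delta$, $0<\delta\le1$, be the image of $\nu$ under the regular Lagrangian flow of $\nabla h$ at time $\delta$. By \cite{AT14}, this flow exists, has bounded compression and has speed $|\nabla h|$. So the $\nu_\delta$ have uniformly bounded densities and supports, and
$$
\frac1\delta W_2^2(\nu,\nu_\delta)\le\int_0^\delta\!\!\int|\nabla h|^2\,d\nu_\sigma\,d\sigma=\int h\,d(\nu_\delta-\nu).
$$
Let $\pi^\delta$ be the optimal plan from $\nu$ to $\nu_\delta$. Its marginals $\mu^\delta_s$ have uniformly bounded densities and supports, and tend weakly to $\nu$ as $\delta\to0$. Thus they converge against bounded Borel functions, and
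$$
\int\!\!\int_0^1\Big|\frac{\dot\gamma_s}{\delta}-\nabla h\Big|^2ds\,d\pi^\delta=\frac{W_2^2(\nu,\nu_\delta)}{\delta^2}-\frac2\delta\int h\,d(\nu_\delta-\nu)+\int_0^1\!\!\int|\nabla h|^2\,d\mu^\delta_s\,ds\ \longrightarrow\ 0 .
$$
It follows that $\int S(\nabla h)\,d\nu=\lim_{\delta\to0}\delta^{-2}\int\!\int_0^1S(\dot\gamma_s)\,ds\,d\pi^\delta\ge0$. Since $\nu$ is arbitrary, $S(\nabla h)\ge0$ a.e. Such functions $h$ are dense in $W^{1,2}$, so the fields $\sum_k\mathbf 1_{E_k}\nabla h_k$, with disjoint Borel sets $E_k$, are dense in $L^2(TM)$. This proves $(i)$.
\end{proof}

\begin{erem}
The alternative ``$N<\infty$ or $\pi$ is optimal'' is used only to construct subsolutions satisfying \eqref{eq-twosided}. We do not know whether Theorem~\ref{thm-main} holds for plans which are not optimal when $N=\infty$.
\end{erem}

\end{document}
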